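\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Ex}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\gD}{{\mathfrak D}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
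\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Abelian varieties of small root discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A number field of root discriminant less than $\pi e^\gamma$ carries only finitely many simple abelian varieties with good reduction everywhere, all dimensions being taken together. Under GRH, the bound becomes $2\pi e^\gamma$, as predicted by Chenevier's automorphic Hermite--Minkowski theorem. Bad primes are allowed, at a cost that depends on their toric ranks. In the same range, the Shafarevich finiteness theorem for curves holds without fixing the genus.
\end{abstract}

\maketitle

\section{Introduction}
We remove the bound on the dimension from the finiteness theorem of Faltings and Zarhin \cite{Fa,Za} when there is little ramification. Let $K$ be a number field of degree $n$ and root discriminant $\varrho_K=|d_K|^{1/n}$. For a finite set $S$ of finite places of $K$, let $N_S$ be the product of their norms $Nv$ and put
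$$
\varrho(K,S)=\varrho_K\,N_S^{1/2n}.
$$
Isogenies, endomorphisms and simplicity are understood over the ground field. The symbol $\Omega$ stands for $4\pi e^\gamma\approx 22.38$, where $\gamma$ is Euler's constant. If GRH holds for Dedekind zeta functions, it may be read as $8\pi e^\gamma\approx 44.76$ in every statement below. Proofs of that hypothesis have very recently been announced, cf.\ \cite{ERH}, but we do not rely on them.

\begin{Def}\label{rd}
Let $A$ be an abelian variety over $K$ and $v$ a finite place. Let $F$ run over the finite extensions of $K_v$ over which $A$ is semistable, with different $\gD_{F/K_v}$ and ramification degree $e_F$. The toric rank $t_v$ of the reduction does not depend on $F$. With $\ord_v(K_v^\times)=\Z$, set
$$
w_v(A)=\inf_F\Big(\ord_v(\gD_{F/K_v})+\frac{1-2^{-t_v}}{2e_F}\Big).
$$
The {\em root discriminant} of $A$ is $\varrho(A)=\varrho_K\prod_v Nv^{\,w_v(A)/n}$.
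\end{Def}

This is an isogeny invariant and does not increase on passing to an isogeny factor. Since $\ord_v(\gD_{F/K_v})\ge 1-1/e_F$, with equality in the tame case, we have
\begin{equation}\label{wss}
w_v(A)=\tfrac12(1-2^{-t_v})\quad\text{if $A$ is semistable at $v$,}
\end{equation}
while $w_v(A)<1$ if a tame $F$ suffices and $w_v(A)\ge\frac14$ at every bad place. Thus $\varrho(A)\le\varrho(K,S)$ if $A$ is semistable and good outside $S$, and $\varrho(A)=\varrho_K$ if $A$ is good everywhere.

\begin{Def}[\cite{BK3}]
One calls $(K,S)$ a {\em Schoof pair} if the absolutely simple semistable abelian varieties over $K$ with good reduction outside $S$ are finite in number.
\end{Def}

Fontaine \cite{Fo} and Abrashkin \cite{Ab} found that there are none for $(\Q,\emptyset)$. Many other pairs have been treated since, as in \cite{BK1,Ca,Sc1,Sc2,CG,BK3}. The method is to determine the simple finite flat group schemes and then their extensions, and it succeeds when certain class groups and unit groups cooperate. As far as we know, finiteness has been obtained only through such case by case classifications.

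The automorphic side suggests a uniform statement. Chenevier \cite[Thm.\ B]{Ch} proved that if $\varrho_K<2\pi e^\gamma$, then the groups ${\rm GL}_m$ over $K$, with $m$ varying, have only finitely many cuspidal algebraic representations of given conductor with weights in $\{0,1\}$. Granting the automorphy of all abelian varieties, such a field should carry only finitely many simple abelian varieties with good reduction everywhere.

We prove this under GRH, with no automorphy, and unconditionally for $\varrho_K<\pi e^\gamma$. More generally, Theorem \ref{main} asserts that {\em for $r<\Omega/4$, there are only finitely many pairs $(K,A)$ with $A$ simple over $K$ and $\varrho(A)\le r$.} In particular, every $(K,S)$ with $\varrho(K,S)<\Omega/4$ is a Schoof pair.

No group schemes need to be classified. In \S\ref{cyc}, we choose a member of the isogeny class whose $\ell$-torsion is spanned by the conjugates of one point, so that the degree of that point bounds the dimension. The discriminant of the \'etale algebra of $A[2]$ is estimated in \S\ref{disc}. Comparison with Odlyzko's bounds in \S\ref{orb} shows that $A[2]$ is rational over a fixed number field, and the theorem follows. Curves and arithmetic surfaces are treated in \S\ref{curves}, and \S\ref{quest} describes what remains open.

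\section{Cyclic Tate modules}\label{cyc}
In this section, $\ell$ is any prime and $K$ any number field. If $A$ is simple, then $D_A=\End(A)\otimes\Q$ is a division algebra. Hence $H_1(A(\C),\Q)$ is a free $D_A$-module, and $V_\ell(A)$ is a free $D_A\otimes\Q_\ell$-module, of rank $k(A)=2\dim A/\dim_\Q D_A$. Put
$$
h(A)=2k(A)\dim A=\frac{(2\dim A)^2}{\dim_\Q D_A}.
$$
This is the dimension of the commutant of $D_A$ in $\End(V_\ell(A))$, and $h(A)\ge 2\dim A$.

\begin{lemma}\label{cyclic}
Let $A_1,\dots,A_s$ be simple and pairwise non-isogenous, and let $1\le m_i\le k(A_i)$. Then $\prod A_i^{m_i}$ is isogenous to an abelian variety $B$ such that $B[\ell]$ is spanned by the Galois conjugates of one point. In particular,
$$
2\dim B\le [K(B[\ell]):K].
$$
\end{lemma}

\begin{proof}
Write $V_i=V_\ell(A_i)$ and $D_i=D_{A_i}\otimes\Q_\ell$. Let $R$ be the $\Z_\ell$-span of the image of $G_K$ in $\End(\bigoplus V_i)$. It preserves the Tate module, so it is a finitely generated $\Z_\ell$-module. By Faltings \cite{Fa}, the $G_K$-module $\bigoplus V_i$ is semisimple, with endomorphism algebra $\prod D_i$. The double centralizer theorem gives
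\begin{equation}\label{dc}
R\otimes\Q_\ell=\prod_i\End_{D_i}(V_i).
\end{equation}

Let $x_{i1},\dots,x_{im_i}$ be part of a $D_i$-basis of $V_i$ and consider $x=(x_{ij})$ in $V=\bigoplus V_i^{m_i}$. A $D_i$-linear map may be prescribed freely on a basis, so $(R\otimes\Q_\ell)\,x=V$ by (\ref{dc}). Thus $Rx$ is a $G_K$-stable lattice in $V$. After scaling $x$, it contains $T=T_\ell(\prod A_i^{m_i})$. It is then the Tate module of the quotient $B$ of $\prod A_i^{m_i}$ by the finite subgroup $Rx/T$. The conjugates of the class of $x$ span $B[\ell]=Rx/\ell Rx$, and there are at most $[K(B[\ell]):K]$ of them.
\end{proof}

\begin{theorem}\label{count}
Let $\cC$ be a class of abelian varieties over $K$, closed under products, isogenies and direct factors. Let $L$ be the compositum of the fields $K(A[\ell])$ for $A$ in $\cC$, and let $h(\cC)\le\infty$ be the sum of $h(A)$ over the isogeny classes of simple members of $\cC$. Then
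$$
h(\cC)\le [L:K]\le \ell^{\,h(\cC)}.
$$
Hence $\cC$ has finitely many simple members up to isogeny if and only if $L/K$ is finite.
\end{theorem}

\begin{proof}
Apply Lemma \ref{cyclic} to any finite set of non-isogenous simple members, with $m_i=k(A_i)$. Then $B$ is in $\cC$ and $\sum h(A_i)=2\dim B\le[L:K]$.

For the other inequality, we may assume that $A_1,\dots,A_s$ represent all the simple members. By (\ref{dc}), the ring $R$ has rank $h(\cC)$ over $\Z_\ell$. For every $A$ in $\cC$, the action of $\Z_\ell[G_K]$ on $T_\ell(A)$ factors through $R$. Hence $\Gal(L/K)$ is a subquotient of $(R/\ell R)^\times$.
\end{proof}

\begin{Rem}
The algebra $R/\ell R$ already figures in Faltings' proof of finiteness in a fixed dimension. There its size is bounded in terms of the dimension, while here we argue in the opposite direction. A kindred principle, used by Khare and Wintenberger \cite{KW}, is that a deformation ring is finite over $\Z_\ell$ once the universal deformation has finite image modulo $\ell$.
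\end{Rem}

\section{The discriminant of $A[2]$}\label{disc}
Let $F$ be a finite extension of $\Q_p$, with normalized valuation $\ord_F$ and prime element $\varpi$. The ramification groups $G_F^u$ are numbered as in \cite[IV]{Se}, so that $G_F^u$ is the inertia group for $-1<u\le0$. A finite $G_F$-set $X$ corresponds to the \'etale algebra $\prod F(x)$, where $x$ runs over representatives of the orbits. Let $a_F(X)$ be the valuation of its discriminant, divided by $|X|$. Then
\begin{equation}\label{orbits}
a_F(X)=\frac1{|X|}\sum_{x\in X}\ord_F(\gD_{F(x)/F})=\int_{-1}^\infty\Big(1-\frac{|G_F^u\backslash X|}{|X|}\Big)\,du.
\end{equation}
The second expression is the conductor-discriminant formula \cite[VI, \S\S2--3]{Se} for the permutation representation on $X$. In the lower numbering, it is the stem field formula of Brumer and Kramer \cite[\S3]{BK2}, who applied it to semistable Galois modules and found the term $\frac12(1-2^{-t})$ below at odd primes.

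Set $m=2\ord_F(2)$. If $\cH$ is a finite flat commutative group scheme over $\cO_F$ killed by $2$, then
\begin{equation}\label{font}
G_F^u \text{ acts trivially on } \cH(\overline F) \text{ for all } u>m-1.
\end{equation}
For $p=2$, this is Fontaine's bound \cite[Th\'eor\`eme A]{Fo}, whose numbering exceeds ours by $1$. For odd $p$, we have $m=0$ and $\cH$ is \'etale.

\begin{lemma}\label{local}
Let $A$ be semistable over $F$, with toric rank $t$. For $u>m-1$, the image of $G_F^u$ in the automorphism group of $A[2]$ has order at most $2$ and fixes a subspace of codimension $t$ pointwise. For $u>m$, the image is trivial.
\end{lemma}

\begin{proof}
We separate the monodromy from a part with good reduction, following Raynaud \cite{Ra2}. An unramified extension of $F$ changes neither $m$ nor the groups $G_F^u$ for $u>-1$. After such an extension, rigid uniformization \cite{BL} provides an extension $\cG$ of an abelian scheme $\cB$ by a split torus $\cT$ of rank $t$ over $\cO_F$, a free subgroup $\Lambda$ of $\cG(F)$ with basis $y_1,\dots,y_t$, and a $G_F$-isomorphism $A(\overline F)\simeq\cG(\overline F)/\Lambda$. We write $\cG$ additively. Then $\cG[2]$ is a subspace of codimension $t$ in $A[2]$, and $A[2]$ is generated by $\cG[2]$ and any halves of the $y_i$.

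Since $\cB(F)=\cB(\cO_F)$ and $\cT$ is split, $\cG(F)=\cG(\cO_F)+\cT(F)$. Moreover, a point of $\cT(F)$ differs by an element of $\cT(\cO_F)$ from one whose coordinates are powers of $\varpi$. So we may write
$$
y_i=y_i'+2z_i,\quad\text{with } y_i'\in\cG(\cO_F)\text{ and } z_i\in\cT\big(F(\sqrt\varpi)\big).
$$
The group scheme
$$
\cH_i=\{(j,x)\in\Z\times\cG \mid 2x=jy_i'\}\,/\,\Z\,(2,y_i')
$$
is an extension of $\Z/2\Z$ by $\cG[2]$ over $\cO_F$, so it is finite and flat. It is killed by $2$, since $2(j,x)=j(2,y_i')$. If $2x_i=y_i'$, then $(1,x_i)$ is a point of $\cH_i$ and $x_i+z_i$ is a half of $y_i$.

Let $u>m-1$. By (\ref{font}), $G_F^u$ fixes $\cG[2]$ pointwise and fixes each $x_i$. An element of $G_F^u$ which also fixes $\sqrt\varpi$ is therefore trivial on $A[2]$. This proves the first claim. The second holds because the ramification break of $F(\sqrt\varpi)/F$ is $m$.
\end{proof}

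We return to the number field $K$. For a finite $G_K$-set $X$, let $d_X$ be the product of the absolute discriminants $|d_{K(x)}|$ over representatives of the orbits. Then
\begin{equation}\label{global}
\varrho_X:=d_X^{1/(n|X|)}=\varrho_K\prod_v Nv^{\,a_{K_v}(X)/n}.
\end{equation}

\begin{proposition}\label{bound}
Let $A$ be an abelian variety over $K$.
\begin{enumerate}[{\rm i)}]
\item For the $G_K$-set $X=A[2]$, we have $\varrho_X\le4\varrho(A)$.
\item If $A$ is semistable and good outside $S$, then $\varrho_{K(A[2])}<4\varrho(K,S)$.
\end{enumerate}
\end{proposition}

\begin{proof}
i) Let $A$ be semistable over the finite extension $F$ of $K_v$. A group of order at most $2$ which fixes $2^{-t_v}|X|$ points has at least $\frac12(1+2^{-t_v})|X|$ orbits. By Lemma \ref{local}, the integrand in (\ref{orbits}) is at most $1$ on $(-1,m-1]$, at most $\frac12(1-2^{-t_v})$ on $(m-1,m]$, and zero afterwards. Hence $a_F(X)\le m+\frac12(1-2^{-t_v})$.

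For each $x$ in $X$, the different of $K_v(x)/K_v$ divides $\gD_{F(x)/K_v}=\gD_{F/K_v}\gD_{F(x)/F}$. Averaging over $x$ gives
$$
a_{K_v}(X)\le\ord_v(\gD_{F/K_v})+\frac{a_F(X)}{e_F}.
$$
Since $m/e_F=2\ord_v(2)$, we get $a_{K_v}(X)\le w_v(A)+2\ord_v(2)$ by varying $F$. Now use (\ref{global}) and $\prod_v Nv^{\ord_v(2)}=2^n$.

ii) Take $X=\Gal(K(A[2])/K)$ and $F=K_v$. The integrand is less than $1$ on $(-1,m-1]$, an interval which is non-empty for $v\,|\,2$. On $(m-1,m]$, it is at most $\frac12$ if $v$ is in $S$ and zero otherwise. Conclude as in (i).
\end{proof}

\section{Counting orbits with the Odlyzko bounds}\label{orb}
The theorem of Odlyzko, and of Serre under GRH, says that $\liminf\varrho_M\ge\Omega$ as the degree of the number field $M$ grows; see \cite{Od}. Equivalently, for each $b<\Omega$ there is a constant $E>0$ such that
\begin{equation}\label{odl}
|d_M|\ge b^{[M:\Q]}e^{-E}\quad\text{for all number fields } M.
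\end{equation}
With Hermite's theorem, it follows that only finitely many number fields have root discriminant below a given constant less than $\Omega$.

\begin{proposition}\label{field}
Fix $K$ and $r<\Omega/4$. There is a finite extension $K_2/K$ containing $K(A[2])$ for every abelian variety $A$ over $K$ with $\varrho(A)\le r$.
\end{proposition}

\begin{proof}
Let $\Sigma$ consist of the places over $2\infty$ and those with $Nv\le r^{4n}$. Since $w_v(A)\ge\frac14$ at bad places, $A$ is good outside $\Sigma$ and $X=A[2]$ is unramified outside $\Sigma$.

Choose $b$ with $4r<b<\Omega$. Apply (\ref{odl}) to the field of each orbit. By Prop.\ \ref{bound}i,
$$
(4r)^{n|X|}\ge d_X\ge b^{\,n|X|}\,e^{-E\,|G_K\backslash X|}.
$$
Thus there are at least $2|X|/c$ orbits, where $c=2E/(n\log(b/4r))$ does not depend on $A$. At most $|X|/c$ of them have more than $c$ elements. So at least $|X|/c$ points of $X$ have degree at most $c$ over $K$.

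Let $K_1$ be the compositum of all extensions of $K$ of degree at most $c$ unramified outside $\Sigma$. It is Galois over $K$, and finite by Hermite's theorem. The points of $X$ rational over $K_1$ form a $G_K$-submodule $Y$ with $|X/Y|\le c$. Every orbit on $X/Y$ then has at most $c$ elements, so $G_{K_1}$ acts trivially on $X/Y$ as well. Hence $\sigma\mapsto\sigma-1$ embeds $\Gal(K_1(X)/K_1)$ in $\Hom(X/Y,Y)$, an elementary abelian $2$-group. We take for $K_2$ the compositum of the finitely many quadratic extensions of $K_1$ unramified outside $\Sigma$.
\end{proof}

\begin{theorem}\label{main}
Let $r<\Omega/4$. Up to isomorphism, there are only finitely many pairs $(K,A)$, where $K$ is a number field and $A$ is a simple abelian variety over $K$ with $\varrho(A)\le r$.
\end{theorem}

\begin{proof}
Since $\varrho_K\le r<\Omega$, there are finitely many $K$ and we may fix one. Apply Lemma \ref{cyclic} with $\ell=2$, $s=1$ and $m_1=1$. The resulting $B$ is isogenous to $A$, so $\varrho(B)\le r$ and Prop.\ \ref{field} gives
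$$
2\dim A\le[K(B[2]):K]\le[K_2:K].
$$
We saw that $A$ is good outside a finite set depending only on $K$ and $r$. By \cite{Fa,Za}, there are finitely many abelian varieties over $K$ of each dimension with good reduction outside that set.
\end{proof}

\begin{corollary}\label{schoof}
Suppose that $\varrho(K,S)<\Omega/4$ and let $\cC$ be the class of semistable abelian varieties over $K$ with good reduction outside $S$. Then $\cC$ has finitely many simple members, so $(K,S)$ is a Schoof pair. Moreover, there is a finite extension $L/K$ with $\varrho_L<4\varrho(K,S)$ such that
$$
\sum_A\frac{(2\dim A)^2}{\dim_\Q D_A}\le[L:K],
$$
where $A$ runs over the simple members of $\cC$ up to isogeny.
\end{corollary}

\begin{proof}
Take $r=\varrho(K,S)$ in Theorem \ref{main}. For $\ell=2$, the field $L$ of Theorem \ref{count} is then finite over $K$. Since $\cC$ is closed under products, $L=K(B[2])$ for some $B$ in $\cC$, and Prop.\ \ref{bound}ii applies.
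\end{proof}

\begin{Ex}
With $S$ empty, Cor.\ \ref{schoof} covers every quadratic field with $|d_K|\le31$ and every cubic field with $|d_K|\le175$. Under GRH, these limits become $125$ and $1401$.

The degree bounds in \cite[Table 2]{BK2} use only the inequality $\varrho_L<4\sqrt N$. So they apply to our $L$ whenever $\varrho(K,S)\le\sqrt N$. If $\End(A)=\Z$, then $(2\dim A)^2\le[L:K]$ and we obtain Table \ref{dims}. Its first column is unconditional and the others assume GRH.
\end{Ex}

\begin{table}[ht]
\small
\begin{tabular}{|l||c|c|c|c|}
\hline
$N$ & 21 & 53 & 79 & 97\\
\hline
$[L:\Q]\le$ & 192 & 1007 & 15766 & 470652\\
\hline
$K=\Q$, \ $N_S\le N$: \ $\dim A\le$ & 6 & 15 & 62 & 343\\
\hline
$K$ quadratic, \ $|d_K|\le N$, \ $S=\emptyset$: \ $\dim A\le$ & 4 & 11 & 44 & 242\\
\hline
\end{tabular}
\medskip
\caption{Dimension bounds when $\End(A)=\Z$}\label{dims}
\end{table}

\begin{Rem}
For $(\Q,\emptyset)$, one knows that $L\subseteq\Q(i)$, cf.\ \cite[\S6]{BK2}. A simple $A$ would have $h(A)\le2$, making it an elliptic curve with complex multiplication defined over $\Q$. This is absurd, and we recover the theorem of Fontaine and Abrashkin without any computation of extensions.
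\end{Rem}

\begin{corollary}\label{overQ}
Each of the following conditions is met by only finitely many simple abelian varieties $A$ over $\Q$. The bounds in parentheses assume {\rm GRH}.
\begin{enumerate}[{\rm i)}]
\item $A$ is semistable and the product of its bad primes is at most $31$ $(125)$.
\item $A$ is semistable and its conductor is at most $980$ $(15683)$.
\item $A$ becomes semistable over a tame extension at each prime and the product of its bad primes is at most $5$ $(11)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $N$ be the product of the bad primes. By (\ref{wss}), we have $\varrho(A)^2\le N$ in (i). In (ii), $\varrho(A)^4$ is at most the conductor $\prod p^{t_p}$, since $2(1-2^{-t})\le t$ for all integers $t\ge0$. In (iii), $\varrho(A)\le N$. Compare with $\pi e^\gamma=5.5954\ldots$ and its double.
\end{proof}

For odd squarefree conductors, (ii) was obtained under GRH in \cite[\S7]{BK2}, by means of stem fields and the classification of irreducible groups generated by transvections. That classification is not needed here.

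The next result does not require an abelian variety. Call a $2$-divisible group over $\cO_K$ {\em simple} if its rational Tate module is irreducible.

\begin{proposition}\label{pdiv}
If $\varrho_K<\Omega/4$, there are only finitely many isogeny classes of simple $2$-divisible groups over $\cO_K$, of all heights.
\end{proposition}

\begin{proof}
Let $L$ be generated over $K$ by the points of all finite flat commutative group schemes over $\cO_K$ killed by $2$. These are closed under products, so (\ref{orbits}) and (\ref{font}) show that every finite subextension of $L/K$ has root discriminant at most $4\varrho_K$. By (\ref{odl}), $L/K$ is finite.

Let $\Gamma_1,\dots,\Gamma_s$ be simple and pairwise non-isogenous. By Tate \cite[Thm.\ 4]{Ta}, their rational Tate modules $V_i$ are pairwise non-isomorphic. Hence any $x$ in $V=\bigoplus V_i$ with no zero component generates $V$, and $\Z_\ell[G_K]\,x$ is a lattice in $V$. After scaling, it contains the Tate module of $\Gamma=\prod\Gamma_i$ and so determines a finite subgroup of the generic fiber of $\Gamma$. The quotient of $\Gamma$ by the schematic closure of that subgroup is a $2$-divisible group $\Gamma'$ over $\cO_K$, cf.\ \cite[\S2]{Ra1}. The points of $\Gamma'[2]$ are rational over $L$ and spanned by one orbit. Thus the heights of the $\Gamma_i$ add up to at most $[L:K]$.
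\end{proof}

\section{Curves of unbounded genus}\label{curves}
Curves over a field are smooth, projective and geometrically connected. We use a bound of Elkies, Howe and Ritzenthaler \cite[Cor.\ 1.4]{EHR}, which makes a result of Serre explicit. Let $A$ be an abelian variety of dimension $d$ over $\F_q$ and let $C$ be a curve of genus $g$ over $\F_q$. If every simple factor of the Jacobian of $C$ is an isogeny factor of $A$, then
\begin{equation}\label{ehr}
g\le23\,d^2q^{2d}\log q.
\end{equation}

\begin{theorem}\label{shaf}
Fix $K$, $S$ and $r<\Omega/4$. There are only finitely many curves over $K$ of genus at least $2$ with good reduction outside $S$ whose Jacobian $J$ satisfies $\varrho(J)\le r$. In particular, if $\varrho(K,S)<\Omega/4$, there are only finitely many semistable curves of genus at least $2$ with good reduction outside $S$.
\end{theorem}

\begin{proof}
Let $A$ be the product of all simple abelian varieties over $K$ that are good outside $S$ and have root discriminant at most $r$. The product is finite by Theorem \ref{main}, and $J$ is an isogeny factor of a power of $A$. The same holds after reduction at a fixed place outside $S$, so (\ref{ehr}) bounds the genus. In each genus, there are finitely many curves by \cite{Fa}. For the last assertion, the Jacobian of a semistable curve is semistable and we take $r=\varrho(K,S)$.
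\end{proof}

\begin{corollary}\label{pi1}
Let $\cX$ be a projective flat curve over $\cO_K$ of genus $g\ge2$, smooth outside $S$, whose geometric fibers are connected and have at worst nodes. If $\varrho(K,S)<\Omega/4$, then the \'etale fundamental group of $\cX$ is finite.
\end{corollary}

\begin{proof}
Let $\cY\to\cX$ be a connected finite \'etale cover. The fibers of $\cY$ over $\cO_K$ are geometrically reduced, so $H^0(\cY,\cO_\cY)$ is finite \'etale over $\cO_K$ by \cite[7.8.10]{EGA}. It is therefore the ring of integers of an extension $K'/K$ unramified at all finite places. Since $\varrho_{K'}=\varrho_K$, there are finitely many possible $K'$.

If $S'$ is the set of places of $K'$ over $S$, then $\varrho(K',S')=\varrho(K,S)$. The generic fiber of $\cY$ is a semistable curve over $K'$ with good reduction outside $S'$, so its genus $g'$ is bounded by Theorem \ref{shaf}. Hence the degree $[K':K](g'-1)/(g-1)$ of the cover is bounded.
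\end{proof}

\section{Some questions}\label{quest}
Theorem \ref{main} fails for large $r$. Keller and Pagano \cite{KP} construct an infinite tower of curves over $\Q$ with good reduction outside a fixed finite set, all semistable over one finite extension of $\Q_p$ at each bad prime $p$; they report an independent construction of such a tower by Chenal. The Jacobians have bounded root discriminant. By the proof of Theorem \ref{shaf}, they have infinitely many simple factors among them.

In two respects, Chenevier's theorem predicts more than we have proved. It allows any fixed conductor, while for us each bad place raises $\varrho(A)$. Also, under a Riemann hypothesis for Rankin--Selberg $L$-functions, his bound $2\pi e^\gamma$ improves to $8\pi e^{\gamma-1}\approx16.47$. Our factor $4$ is the least value at a prime $\ell$ of Fontaine's bound $\ell^{\ell/(\ell-1)}$, and his factor $e$ is the limit of that expression as $\ell\to1$.

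\vspace{5pt}

{\bf Q1}. Does Theorem \ref{main} hold for all $r<8\pi e^{\gamma-1}$?

{\bf Q2}. Is there a set $S$ for which $(\Q,S)$ is not a Schoof pair?

\vspace{5pt}

\noindent By Theorem \ref{count}, for such an $S$ and every prime $\ell$, the $\ell$-division points of the semistable abelian varieties good outside $S$ would generate an infinite extension of $\Q$.

\end{document}
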